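\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{satz}{Theorem}[section]
\newtheorem{defin}[satz]{Definition}
\newtheorem{hl}[satz]{Proposition}
\newtheorem{lem}[satz]{Lemma}
\newtheorem{ko}[satz]{Corollary}
\newcommand{\F}{\mathbb{F}}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\pf}{\noindent Proof: }
\newcommand{\epf}{\hfill$\Box$\par\vspace{2mm}}

\begin{document}

\title{If all geodesics come back on a real projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a $C^\infty$ Riemannian metric on $\RP^n$, $n\ge2$, let $\Delta(T)$ be the largest distance between the endpoints of a geodesic of length $T$. We show that the curvature is constant if $\Delta(T_k)$ is less than the injectivity radius for a sequence $T_k\to\infty$ with $T_{k+1}/T_k\to1$. No larger multiple of the injectivity radius has this property. The curvature is also constant if $\liminf_{T\to\infty}\Delta(T)=0$, for instance if the geodesic flow is equicontinuous. Thus the rigidity of metrics with only closed geodesics survives when the geodesics return only roughly. We also prove a stability estimate of optimal order whose constant depends neither on the return time nor on the dimension.
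\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Pries showed in [P1] that a metric on $\RP^2$ with only closed geodesics has constant curvature, by reducing the problem to Green's theorem [Gr]. Lin and Schmidt [LS] obtained the same conclusion on $\RP^n$, $n\ge4$, from the solution of Berger's conjecture for spheres of these dimensions by Radeschi and Wilking [RW]. The remaining case $S^3$ of that conjecture is proved in a recent preprint of Dittmer [D]. In all these results every geodesic has to close up exactly. For closed surfaces Pries [P2] also showed that an equicontinuous geodesic flow has only closed orbits.

We prove that in every dimension a rough return is enough. Put
$$\Delta(T)=\max\{\,d(\gamma(0),\gamma(T))\ \mid\ \gamma \mbox{ a unit speed geodesic}\,\}.$$
By Theorem \ref{main}, a metric on $\RP^n$ has constant curvature if
$$\Delta(T_k)<\mathrm{inj}\quad\mbox{for a sequence } T_k\to\infty \mbox{ with } T_{k+1}/T_k\to1,$$
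and also if $\liminf_{T\to\infty}\Delta(T)=0$. When all geodesics are closed, $\Delta$ vanishes at the multiples of a common period, so each criterion contains the known rigidity theorems. We do not use those theorems or Berger's conjecture. The first criterion is false with $c\cdot\mathrm{inj}$ in place of $\mathrm{inj}$, for every $c>1$. Both criteria follow from the estimates in Theorem \ref{est}, which give for example
$$2\,\mathrm{diam}\le\Big(1+\frac{4\Delta(T)}{\mathrm{inj}}\Big)\,\mathrm{sys}
\qquad\mbox{if } T\ge \mathrm{sys}\mbox{ and }\Delta(T)<\frac{\mathrm{inj}}2 .$$

The proof has two steps. First, a rough return forces a sublevel set of the loop space to have the same cohomology as one for the round metric. This is an approximate form of the Bott--Samelson theorem [Bs, Chapter 7], and we prove it with the sheaf kernels of [GKS] and [PS]. Second, a module property of this cohomology passes from a level to half that level. The idea of comparing the levels $s$ and $2s$ by letting the half-period shift act on reflection-equivariant cohomology comes from OpenAI's proof that spheres carry infinitely many closed geodesics [O]. Shelukhin [Sh] had used Smith theory in a similar way for Hamiltonian maps.

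Throughout, $M=\RP^n$ with $n\ge2$ carries a $C^\infty$ metric $g$, and $S$ is its Riemannian universal cover with deck involution $\sigma$. Cohomology means sheaf (\v Cech) cohomology with coefficients in $\F=\mathbb{Z}/2$.

\section{Preliminaries}

Let $\iota$ be the injectivity radius of $M$ and $\ell$ its systole, the length of a shortest noncontractible loop. Then $d(x,\sigma x)\ge\ell\ge2\iota$ for all $x\in S$. The function $\Delta$ is continuous and even, and $\Delta(T+T')\le\Delta(T)+\Delta(T')$.

\begin{defin}
$\Lambda=\Lambda_0\sqcup\Lambda_1$ is the space of continuous loops $\mathbb{R}/\mathbb{Z}\to M$, where $\Lambda_0$ consists of the contractible ones and $M\subset\Lambda_0$ of the constant ones. For $x,y\in S$ let $\Omega_{x,y}$ be the space of continuous paths $[0,1]\to S$ from $x$ to $y$. A superscript $s$ denotes the compact subspace of maps with Lipschitz constant at most $s$.
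\end{defin}

Recall that $H^m(\Omega_{x,y})$ is $\F$ for $m=0,n-1,2(n-1),\dots$ and zero otherwise. Let $K_s$ be the derived direct image of the constant sheaf under the endpoint map to $S\times S$, defined on the compact space of $1$-Lipschitz paths $[0,s]\to S$. Its stalk at $(x,y)$ is $H^*(\Omega^s_{x,y})$.

\begin{lem}\label{morse}
\begin{enumerate}[i)]
\item If $s<\iota$, then $K_s$ is the constant sheaf on $\{d(x,y)\le s\}$. If $s<2\iota$, then $\Omega_{x,x}^s$ is contractible.
\item If no geodesic from $x$ to $y$ has length in $[s,s']$, then the restriction $H^*(\Omega^{s'}_{x,y})\to H^*(\Omega^s_{x,y})$ is bijective.
\item If no geodesic from $x$ to $y$ has length $s$, then $K_s$ is locally constant near $(x,y)$.
\end{enumerate}
\end{lem}

\pf In i) the paths stay at distance less than $\iota$ from $x$. Replacing $\gamma|_{[0,\tau]}$ by the minimizing geodesic, $0\le\tau\le1$, contracts each nonempty path space.

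For the compact spaces of broken geodesics of energy at most $s^2$, assertion ii) is Morse theory [Mi, \S\S16--17] and iii) is Ehresmann's theorem. The map from $\Omega^s_{x,y}$ to such a space which remembers the break points is bijective in cohomology. Indeed, reparametrization nearly by arc length inverts it up to homotopy after $s$ is increased by an arbitrary $\eta>0$, and we let $\eta\to0$ using the continuity of \v Cech cohomology. \epf

Let $\Phi_s$ be convolution with $K_s$ on the bounded derived category of sheaves on $S$. Concatenation of paths and proper base change give $\Phi_s\Phi_{s'}=\Phi_{s+s'}$.

\begin{satz}[Guillermou--Kashiwara--Schapira]\label{gks}
$\Phi_s$ is an equivalence of categories for every $s\ge0$.
\end{satz}

\pf For small $s$ the constant sheaf on $\{d\le s\}$ is an invertible kernel, see [GKS] and [PS]. The general case follows from $\Phi_s=(\Phi_{s/N})^N$. \epf

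The commuting involutions $(r\gamma)(\tau)=\gamma(-\tau)$ and $(\rho\gamma)(\tau)=\gamma(\tau+\frac12)$ act on $\Lambda$, and $r$ acts freely on $\Lambda_1$. We write $H_r^*$ and $H^*_{r,\rho}$ for Borel cohomology, and $t,u$ for the classes of degree one dual to $r,\rho$. Let $a\in H_r^1(\Lambda)$ be the pullback of the generator of $H^1(M)$ under $\gamma\mapsto\gamma(0)$. On $\Lambda_0$ we extend $a$ to $H^1_{r,\rho}$ as the class of the equivariant double cover of $\Lambda_0$ by the loops in $S$.

The fixed points of $\rho$ in $\Lambda_0^{2s}$ are the doubled loops $\tau\mapsto\gamma(2\tau)$, $\gamma\in\Lambda^s$. We identify this fixed set with $\Lambda_0^s\sqcup\Lambda_1^s$. Since $\rho$ exchanges the two lifts of a doubled loop exactly when $\gamma$ is noncontractible,
\begin{equation}\label{twist}
a\ \mbox{ restricts to }\ a+iu\in H^*_r(\Lambda_i^s)[u],\qquad i=0,1.
\end{equation}

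\begin{satz}[Borel, Quillen]\label{loc}
Let $r,\rho$ be commuting involutions of a compact space $X$, and let $Y\subset X^\rho$ be closed and invariant. The restriction $H^*_{r,\rho}(X,Y)\to H_r^*(X^\rho,Y)[u]$ becomes bijective after inverting $u(u+t)$. If $H^*(X)$ is finite dimensional, then $\dim H^*(X)\equiv\dim H^*(X^r) \pmod 2$.
\end{satz}

\pf This is the localization theorem [Q, \S4], as $u(u+t)$ restricts to zero precisely on the subgroups not containing $\rho$. For the last claim, the $\F[t]$-module $H_r^*(X)$ has rank $\dim H^*(X^r)$, and by the Gysin sequence each cyclic torsion summand adds $2$ to $\dim H^*(X)$. \epf

The projective lines, parametrized with constant round speed, form a copy of the unit tangent bundle in $\Lambda_1$. Its quotient by $r$ is the manifold of pairs of orthogonal lines in $\mathbb{R}^{n+1}$, and the two line bundles have Stiefel--Whitney classes $a$ and $a+t$. Its cohomology ring is
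$$B=\F[a,t]/J,\qquad J=(a^{n+1},h_n),\qquad h_j=\sum_{i=0}^j a^i(a+t)^{j-i}.$$
The top class of $B$ is $\omega=a^nt^{n-1}=a^nh_{n-1}$, of degree $2n-1$. Let $J_k\subset\F[a,t,u]$ be the ideal generated by $J$ if $k$ is even, and its image under $a\mapsto a+u$ if $k$ is odd.

\begin{lem}\label{round}
There are classes $\theta_k$ of degree $d_k=(2k-1)(n-1)$ such that
$$\cH:=H^*_{r,\rho}(\Lambda_0,M)=\bigoplus_{k\ge1}\theta_k\cdot\F[a,t,u]/J_k .$$
For the round metric of curvature one, the cohomology modulo $M$ of the energy sublevel set just above length $2m\pi$ is the quotient formed by the first $m$ summands. In particular the corresponding groups $H_r^*$, obtained by reducing modulo $u$, are free $B$-modules. Moreover $h_n=0$ in $H^*_r(\Lambda_1)$.
\end{lem}

\pf We use the round energy on the homotopy equivalent space of $H^1$-loops. The geodesics of length $2k\pi$ form a nondegenerate critical manifold of index $d_k$, a copy of the unit tangent bundle [Z]. They are the doubles of the geodesics of length $k\pi$. By (\ref{twist}) and the Thom isomorphism, the relative cohomology at this level is a cyclic module $\F[a,t,u]/J_k$ generated in degree $d_k$.

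By induction the cohomology below this level is generated as a module in degrees at most $d_{k-1}\le d_k-2$. The connecting homomorphism is linear and vanishes on these generators, so it is zero. Hence $\cH$ has a filtration $\cH=\cH_1\supset\cH_2\supset\cdots$ with $\cH_k/\cH_{k+1}\cong\F[a,t,u]/J_k$. Let $\theta_k$ be the nonzero element of $\cH_k$ of lowest degree $d_k$. It remains to show $J_k\theta_k=0$.

First note that $\theta_k$ is nonzero on the based loop space. There the critical manifolds are spheres $S^{n-1}$ with the same indices $d_k$, so $\theta_k$ restricts to a Thom class, and the based energy is perfect by a count of Betti numbers.

If $f$ is one of the two generators of $J_k$, then $f\theta_k$ lies in $\cH_{k+1}$, which starts in degree $d_k+2n-2$. So $f\theta_k=0$ if $\deg f<2n-2$. If $\deg f=2n-2$, then $f\theta_k$ is $0$ or $\theta_{k+1}$. The latter is impossible since $f$ vanishes on the based loop space. This leaves only $n=2$ and $\deg f=3$. In that case $Sq^1\theta_k$ is a linear form times $\theta_k$ and $Sq^1h_2=a^3+ah_2$. For even $k$, applying $Sq^1$ to $h_2\theta_k=0$ gives $a^3\theta_k=0$. For odd $k$ replace $a$ by $a+u$.

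In $\Lambda_1$ the class $h_n$ vanishes on the lowest critical manifold, and the next one has index $2n-2\ge n$. The same argument gives $h_n=0$. \epf

\begin{defin}
The width of $g$ is $W=\inf\{s\mid \omega\ne0 \mbox{ in } H_r^*(\Lambda_1^s)\}$.
\end{defin}

Thus $W$ is the min-max length attached to the family of all projective lines, and $\ell\le W<\infty$. By continuity $\omega\neq0$ on $\Lambda_1^W$.

\begin{satz}[Green, Berger, Kazdan, Weinstein, Yang]\label{wied}
Suppose that for every $x\in S$ all geodesics from $x$ are minimizing up to time $\ell$ and meet at that time in one point. Then the curvature is constant.
\end{satz}

\pf See [Gr], [Bs, Appendices D and E] and [Y]. \epf

Part ii) of the next lemma is a Lusternik--Schnirelmann argument of the kind used in [MS].

\begin{lem}\label{width}
\begin{enumerate}[i)]
\item Any two points of $M$ lie on a noncontractible loop of length at most $W$. In particular $2\,\mathrm{diam}(M)\le W$.
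\item If $W=\ell$, then $g$ has constant curvature.
\end{enumerate}
\end{lem}

\pf i) Let $p,q\in M$. The complement of a point retracts to $\RP^{n-1}$. So $a^n$ vanishes on the open set of loops with $\gamma(0)\ne p$, and $h_{n-1}$ vanishes on the open set of loops that miss $q$. The second claim is Lemma \ref{round} for $\RP^{n-1}$ if $n\ge3$. For $n=2$ we have $h_1=t$, which vanishes because $r$ changes the sign of the winding number in $\RP^1$. As $a^nh_{n-1}\ne0$, the two sets do not cover $\Lambda_1^W$.

ii) The set $\Lambda_1^\ell$ consists of closed geodesics. The tangent line at time $0$ embeds $\Lambda_1^\ell/r$ as a compact subset of the projectivized tangent bundle, a connected manifold of dimension $2n-1$. This subset has nonzero cohomology in degree $2n-1$, so it is everything. Hence every geodesic from $x\in S$ reaches $\sigma x$ at time $\ell\le d(x,\sigma x)$, and Theorem \ref{wied} applies. \epf

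\section{Return times on $\RP^n$}

We first determine the cohomology of the based loop spaces just after a rough return.

\begin{hl}\label{bs}
Let $\Delta(T)<\epsilon<\iota\le T$ and $s=T+\epsilon$. There is an even integer $k\ge0$ such that, for every $x\in S$, the restriction $H^m(\Omega_{x,x})\to H^m(\Omega^s_{x,x})$ is bijective for $m\le k(n-1)$, and $H^m(\Omega^s_{x,x})=0$ for $m>k(n-1)$.
\end{hl}

\pf Fix $x$. Let $\cF_0$ be the skyscraper sheaf at $x$ and $\cF_\tau=\Phi_\tau\cF_0$, with stalk $H^*(\Omega^\tau_{x,p})$ at $p$. The endpoints of the geodesics of length $T$ from $x$ form a connected set, which is covered by the disjoint open $\epsilon$-balls around $x$ and $\sigma x$. It therefore lies in one of them. Call its centre $y$ and put $z=\sigma y$. A geodesic from $x$ with length in $[T-\epsilon,T+\epsilon]$ ends at distance less than $2\epsilon$ from $y$, hence not at $z$.

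Let $D$ be the closed $\epsilon$-ball around $y$. Choose a continuous map $c:S\to S$ that collapses $D$ to $y$, maps $S-D$ homeomorphically onto $S-\{y\}$, moves no point by more than $\epsilon$, and is the identity near $z$. A radial map supported in a slightly larger ball will do. Put $\cG=Rc_*\cF_T$. By Lemma \ref{morse} iii), $\cG$ is locally constant on $S-\{y\}\cong\mathbb{R}^n$, so there it is a constant complex. Its stalks at $z$ and at $y$ are
$$V=H^*(\Omega^T_{x,z})\cong H^*(\Omega^s_{x,z}),\qquad V_+=H^*(D;\cF_T)=H^*(\Omega^s_{x,y}).$$

\emph{Step 1: every endomorphism of $\cG$ acts on $V$ as zero or as the identity.}
The graph of $c$ and its transpose are closed subsets of $\{d\le\epsilon\}$. Restricting the kernel $K_\epsilon$ to them gives natural transformations $\Phi_\epsilon\to Rc_*$ and $\Phi_\epsilon\to c^{-1}$. As the fibres of $c$ are contractible, we obtain morphisms
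$$\alpha:\cF_{T+\epsilon}\to\cG,\qquad
\beta:\cG=Rc_*\Phi_\epsilon\cF_{T-\epsilon}\to Rc_*c^{-1}\cF_{T-\epsilon}=\cF_{T-\epsilon}.$$
On the stalks at $z$ they are the restriction maps, which are bijective by Lemma \ref{morse} ii). By Theorem \ref{gks} and Lemma \ref{morse} i),
$$\mathrm{Hom}(\cF_{T+\epsilon},\cF_{T-\epsilon})\cong\mathrm{Hom}(\cF_{2\epsilon},\cF_0)=H^0(\Omega^{2\epsilon}_{x,x})^*=\F .$$
We may assume $V\neq0$, and then $\beta\alpha\ne0$. So $\beta e\alpha\in\{0,\beta\alpha\}$ for every endomorphism $e$ of $\cG$, which proves the claim.

\emph{Step 2: a linear model.} Let $i$ and $j$ be the inclusions of $\{y\}$ and of its complement. There is an exact triangle $j_!V\to\cG\to i_*V_+\to j_!V[1]$. By adjunction its last morphism is the same as the restriction $V_+\to V\otimes H^*(S^{n-1})$ to a punctured ball around $y$. This has two components $f_0,f_1:V_+\to V$, of degrees $0$ and $1-n$. Graded endomorphisms $p_+$ of $V_+$ and $p$ of $V$ with $f_0p_+=pf_0$ and $f_1p_+=pf_1$ can be completed to an endomorphism of the triangle. Step 1 then shows that $p$ is zero or the identity.

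The triangle also gives an exact sequence
$$H^m(S;\cG)\to V_+^m\stackrel{f_1}{\longrightarrow}V^{m+1-n}\to H^{m+1}(S;\cG).$$
Here $H^*(S;\cG)=\F$, since the space of $1$-Lipschitz paths $[0,T]\to S$ starting at $x$ is contractible. Hence $V_+^0=\F\cdot1$, and $f_1$ maps the part of $V_+$ of positive degree bijectively onto $V$. Define $\nu:V_+\to V_+$, of degree $n-1$, by $f_1\nu=f_0$.

\emph{Step 3: $V_+$ is spanned by the elements $\nu^b1$.} This is clear if $V=0$, so let $V\ne0$. As $V_+$ is bounded in degree, there is a largest $N$ with $\nu^N1\ne0$. Choose a linear form $\lambda$ with $\lambda(\nu^N1)=1$. Put
$$p_+(v)=\lambda(\nu^{N-b}v)\,\nu^b1\qquad\mbox{if }\deg v=b(n-1),\ 0\le b\le N,$$
and $p_+=0$ in all other degrees. Then $p_+$ commutes with $\nu$ and fixes $1$. It preserves $\ker f_1$, so it induces a map $p$ with $f_1p_+=pf_1$, and then also $f_0p_+=pf_0$. Since $p$ fixes $f_0(1)=1\ne0$, Step 2 gives $p=\mathrm{id}$. It follows that $p_+=\mathrm{id}$, as claimed.

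\emph{Step 4: conclusion.} Let $\cF_\infty$ be the direct image of the constant sheaf under the endpoint map of the space of all continuous paths starting at $x$. It is locally constant with stalks $H^*(\Omega_{x,p})$, and $H^*(S;\cF_\infty)=\F$. So $f_0$, $f_1$ and $\nu$ are defined for $\cF_\infty$ too, and they commute with the restriction $\cF_\infty\to\cF_T$. Therefore the basis $1,\nu1,\dots,\nu^N1$ of $V_+$ comes from $H^*(\Omega_{x,y})$, and the basis $f_1(\nu1),\dots,f_1(\nu^N1)$ of $V$ comes from $H^*(\Omega_{x,z})$. One of the points $y,z$ is $x$. This proves the assertion at $x$ for some integer $k$, with $\dim H^*(\Omega^s_{x,x})=k+1$.

The loops in $\Omega^s_{x,x}$ fixed by $r$ run out and back along one path, and they form a contractible set. So $k$ is even by Theorem \ref{loc}. Finally, every unit speed geodesic of $M$ satisfies
$$d(\gamma(0),\gamma(s))\ge d(\gamma(0),\gamma(\epsilon))-\Delta(T)=\epsilon-\Delta(T)>0 .$$
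By Lemma \ref{morse} iii), $K_s$ is locally constant along the diagonal, so $k$ does not depend on $x$. \epf

\begin{defin}
A level $s>0$ is good if $H_r^*(\Lambda_0,M)\to H_r^*(\Lambda_0^s,M)$ is surjective and $H_r^*(\Lambda_0^s,M)$ is a free $B$-module.
\end{defin}

\begin{lem}\label{good}
If $\Delta(T)<\epsilon<\iota\le T$, then $T+\epsilon$ is good.
\end{lem}

\pf Let $s$ and $k$ be as in Proposition \ref{bs}. Evaluation at time $0$ maps the Borel constructions of $\Lambda_0$ and $\Lambda_0^s$ for $r$ to $M\times\RP^\infty$, with fibres $\Omega_{x,x}$ and $\Omega_{x,x}^s$. The first map is a fibre bundle and the second is proper. Let $\mathcal{E}$ and $\mathcal{E}_s$ be the derived direct images of the constant sheaves, and let $\mathcal{T}=\tau^{\le k(n-1)}\mathcal{E}$ be the truncation. By Proposition \ref{bs} the composition $\mathcal{T}\to\mathcal{E}\to\mathcal{E}_s$ is an isomorphism on stalks. Thus
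$$H^*(M\times\RP^\infty;\mathcal{T})\to H_r^*(\Lambda_0)\to H_r^*(\Lambda_0^s)$$
is an isomorphism of $\F[a,t]$-modules, and the second arrow is surjective.

Since $k$ is even, the same holds for the round energy sublevel set just above length $k\pi$, whose fibres have the same cohomology. So the two sublevel sets have isomorphic modules $H_r^*$, by an isomorphism that preserves $1$. As $M$ is an equivariant retract, the cohomology relative to $M$ is in both cases the quotient by the submodule generated by $1$. It is free over $B$ by Lemma \ref{round}. \epf

\begin{lem}\label{half}
If $2s$ is good, then $s$ is good and $s\notin[\ell,W)$.
\end{lem}

\pf Put $A=H^*_{r,\rho}(\Lambda_0^{2s},M)$ and consider the Gysin sequence
$$\cdots\to A\stackrel{u}{\longrightarrow}A\to H_r^*(\Lambda_0^{2s},M)\to A\stackrel{u}{\longrightarrow}\cdots .$$
By Lemma \ref{round} and the hypothesis, $\cH$ maps onto $H_r^*(\Lambda_0^{2s},M)$, and this map factors through $A$. Hence $u$ is injective on $A$ and $A/uA=H_r^*(\Lambda_0^{2s},M)$. This is a free module over the local ring $B$, generated by the $\theta_k$. So some of them, say those with $k\in I$, form a basis. The map
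\begin{equation}\label{split}
\bigoplus_{k\in I}\theta_k\cdot\F[a,t,u]/J_k\longrightarrow A
\end{equation}
is bijective modulo $u$, and both sides are graded, bounded below and free of $u$-torsion. Therefore (\ref{split}) is an isomorphism. In particular $\cH\to A$ is surjective.

Put $N_0=H_r^*(\Lambda_0^s,M)$ and $N_1=H_r^*(\Lambda_1^s)$. By Theorem \ref{loc}, $A$ and $N_0[u]\oplus N_1[u]$ become isomorphic after inverting $u(u+t)$. This polynomial is monic in $u$, so each $N_i$ embeds in the localization. As a power of $t$ annihilates $A$, it annihilates $N_i$, and it suffices to invert $u$:
$$A[u^{-1}]\cong N_0[u^{\pm1}]\oplus N_1[u^{\pm1}].$$
By (\ref{twist}) the equivariant class $a$ is nilpotent on the first summand. On the second $a+u$ is nilpotent, so $a$ is invertible. The same two statements hold for the summands of (\ref{split}) with even and with odd $k$, once $u$ is inverted. Hence the two decompositions agree. With (\ref{twist}) and the definition of $J_k$ this shows that $N_i[u^{\pm1}]$ is a free $B[u^{\pm1}]$-module for the original action of $a$ and $t$ on $N_i$. Setting $u=1$, we see that $N_0$ and $N_1$ are free $B$-modules.

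The surjection $\cH[u^{-1}]\to N_0[u^{\pm1}]$ factors through $H_r^*(\Lambda_0,M)[u^{\pm1}]$. So $H_r^*(\Lambda_0,M)\to N_0$ is surjective and $s$ is good. If $s\ge\ell$, then $1\in N_1$ is nonzero. Having degree zero, it belongs to a $B$-basis of $N_1$. Thus $\omega\ne0$ on $\Lambda_1^s$ and $s\ge W$. \epf

\begin{satz}\label{est}
Every metric on $\RP^n$ satisfies the following.
\begin{enumerate}[i)]
\item If $2^j\ell\le T\le2^jW-\iota$ for some integer $j\ge1$, then $\Delta(T)\ge\iota$.
\item If $T\ge\ell$ and $\Delta(T)<\iota/2$, then
$$2\,\mathrm{diam}(M)\le W\le\Big(1+\frac{4\Delta(T)}{\iota}\Big)\ell .$$
\end{enumerate}
\end{satz}

\pf Lemmas \ref{good} and \ref{half} show that
\begin{equation}\label{key}
\Delta(T)<\epsilon<\iota\le T\quad\Longrightarrow\quad 2^{-j}(T+\epsilon)\notin[\ell,W)\ \mbox{ for all } j\ge1 .
\end{equation}
If i) failed, any $\epsilon$ between $\Delta(T)$ and $\iota$ would contradict (\ref{key}).

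For ii) take $\Delta(T)<\epsilon<\iota/2$ and let $N$ be the largest integer with $N\epsilon<\iota$. Then $N\ge2$ and $N\ge\iota/(2\epsilon)$. Let $j$ be the largest integer with $h:=2^{-j}(T+\epsilon)\ge\ell/N$. Then $j\ge1$ and $h<2\ell/N$. The integer $k=\lceil\ell/h\rceil$ satisfies $k\le N$ and $\ell\le kh<\ell+h$. Since $\Delta(kT)<k\epsilon<\iota$, we can apply (\ref{key}) to $kT$ and $k\epsilon$. This gives
$$W\le kh<\Big(1+\frac2N\Big)\ell\le\Big(1+\frac{4\epsilon}{\iota}\Big)\ell .$$
Now let $\epsilon\to\Delta(T)$ and use Lemma \ref{width} i). \epf

We come to the main result.

\begin{satz}\label{main}
For a $C^\infty$ metric $g$ on $\RP^n$, $n\ge2$, the following are equivalent.
\begin{enumerate}[i)]
\item $g$ has constant curvature.
\item All geodesics are closed.
\item The geodesic flow $(\phi_T)_{T\in\mathbb{R}}$ on the unit tangent bundle is equicontinuous.
\item $\liminf_{T\to\infty}\Delta(T)=0$.
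\item There is a sequence $T_k\to\infty$ with $T_{k+1}/T_k\to1$ and $\Delta(T_k)<\iota$.
\end{enumerate}
\end{satz}

\pf Clearly i) implies ii) and v). Under ii) the flow is periodic by Wadsley's theorem [Wa], [Bs, Lemma 7.11], which gives iii). Under iii) some sequence $\phi_{T_k}$ with $T_{k+1}-T_k\to\infty$ converges uniformly. Then $\phi_{T_{k+1}-T_k}$ converges uniformly to the identity, which gives iv).

By Lemma \ref{width} ii) it remains to deduce $W=\ell$ from iv) and from v). For iv) this is Theorem \ref{est} ii). Assume v) and $W>\ell$. The ratio of the endpoints of $[2^j\ell,2^jW-\iota]$ tends to $W/\ell>1$, so for large $j$ this interval contains some $T_k$. This contradicts Theorem \ref{est} i). \epf

\begin{ko}
Let $g$ be a metric on $\RP^n$ whose curvature is not constant.
\begin{enumerate}[i)]
\item There are $\epsilon>0$ and a $C^2$-neighbourhood of $g$ in which every metric satisfies $\Delta(T)\ge\epsilon$ for all $T$ at least as large as its systole.
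\item The set $E=\{T>0\mid\Delta(T)<\iota/2\}$ has density zero.
\end{enumerate}
\end{ko}

\pf The ratio $W/\ell>1$ depends continuously on the metric in the $C^0$-topology, and $\iota$ is locally bounded below in the $C^2$-topology. So i) follows from Theorem \ref{est} ii).

If $E$ had positive upper density, there would be a finite maximal family of disjoint translates $E+t_1,\dots,E+t_m$. Every translate of $E$ meets one of them, so the sets $t_i+(E-E)$ cover $\mathbb{R}$. Thus $E-E$ has bounded gaps. Since $\Delta<\iota$ on $E-E$, condition v) of Theorem \ref{main} would hold. \epf

\begin{ko}
Let $\Gamma\subset O(n+1)$ be a finite group of even order acting freely on $S^n$. Every metric on $S^n/\Gamma$ with $\liminf_{T\to\infty}\Delta(T)=0$ has constant curvature.
\end{ko}

\pf Let $\Delta(T)$ be smaller than the injectivity radius. For each geodesic $\gamma$ of the universal cover there is a unique $f\in\Gamma$ with $d(\gamma(T),f\gamma(0))\le\Delta(T)$. By connectedness of the unit tangent bundle, $f$ does not depend on $\gamma$. Hence $d(\gamma(|\Gamma|T),\gamma(0))\le|\Gamma|\Delta(T)$. An element of order two in $\Gamma$ equals $-\mathrm{Id}$, so Theorem \ref{main} applies to the cover $\RP^n$. \epf

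\section{Examples}

Small perturbations of the round metric $g_0$ show that the estimates above cannot be improved in two respects.

\begin{hl}
For every $n\ge2$ and $c>1$ there is a metric of nonconstant curvature on $\RP^n$ with $\Delta(T)<c\,\iota$ for all $T$. Moreover, the term $4\Delta(T)/\iota$ in Theorem \ref{est} ii) cannot be replaced by a function of $\Delta(T)/\iota$ that vanishes faster than linearly at zero.
\end{hl}

\pf Let $f\ge0$ be smooth and supported in a small ball around $p$, with $f(p)>0$. Put $g_\delta=(1+\delta f)^2g_0$ for small $\delta>0$. No length decreases and some projective line misses the support of $f$, so $\ell=\pi$. Every path from $p$ to a point at round distance $\pi/2$ has to leave a fixed ball on which $f\ge f(p)/2$. Hence $2\,\mathrm{diam}\ge\pi+c_1\delta$ with $c_1>0$, and the curvature is not constant.

As $\delta\to0$, both $\iota$ and the diameter tend to $\pi/2$. Since $\Delta\le\mathrm{diam}$, the first claim follows. The geodesic flow depends smoothly on $\delta$, so $\Delta(\pi)\le c_2\delta$. This gives the second claim. \epf

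It matters that the geodesics return at a common time. On the antipodal quotient of an ellipsoid of revolution every geodesic is periodic or quasi-periodic, although the curvature need not be constant. Reversibility, which enters through $r$, matters too: Katok's Finsler metrics [Ka] descend to $\RP^n$, and with irrational parameters their geodesic flows are equicontinuous but not periodic.

We have not been able to drop the condition $T_{k+1}/T_k\to1$ from Theorem \ref{main} v). That is, we do not know whether nonconstant curvature forces $\Delta(T)\ge\iota$ for all large $T$. Theorem \ref{est} gives this on a set of times of positive lower density, and gives a smaller positive lower bound for all $T\ge\ell$.

\end{document}
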